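\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\nmExt}{\mathsf{nmExt}}
\newcommand{\acb}{\mathsf{AdvCB}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\sch}{\mathsf{sch}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}

\title{Non-Malleable Extractors and Privacy Amplification against Quantum Adversaries: Asymptotically Optimal Constructions}
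\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Against classical adversaries, explicit non-malleable extractors and two-round privacy amplification protocols are known with asymptotically optimal parameters. Much less is known when the adversary has quantum side information. Below entropy rate $1/2$, the best extractor (Boddu, Jain and Kapshikar) needs seed length and entropy $O(\log^7(n/\eps))$, so a secret of entropy $k$ supports a security parameter of only about $k^{1/7}$.

We close this gap with the following explicit constructions.
\begin{enumerate}
\item A quantum-proof non-malleable extractor with $m$ output bits, seed length $O(m+\log(n/\eps))$ and entropy requirement $O(m+\log\log n+\log(1/\eps))$.
\item A two-round privacy amplification protocol against an active quantum adversary, with entropy loss $O(s+\log\log n)$ for every security parameter $s$ up to $\Omega(k)$.
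\item A non-malleable code against entangled $2$-split-state tampering, with constant rate and exponentially small error.
\end{enumerate}
Our starting point is the entropy recycling technique of Li (CCC 2019). We apply it at every scale of a recursion. This gives $2^s$ two-party protocols on $O(s)$-bit inputs, none of which can be imitated by entangled parties who must speak in the order prescribed by another.
\end{abstract}

\section{Introduction}

In privacy amplification \cite{BBR88}, two parties share a weak secret and want to turn it into a uniform key by talking over a public channel. If the adversary only listens, a strong seeded extractor solves the problem. If she can also change the messages, the standard tool is a non-malleable extractor \cite{DW09}. This paper studies both objects when her information about the secret is a quantum state. Classical security does not imply quantum security, even for ordinary extractors \cite{GKKRW07}.

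We write $\approx_\eps$ for trace distance at most $\eps$, and $U_m$ for an independent uniform $m$-bit string.

\begin{definition}
A state $\sum_x|x\rangle\langle x|\otimes\rho_x$ of a classical $X$ and a quantum $E$ has \emph{min-entropy} $H_{\min}(X|E)\ge k$ if there is a density matrix $\sigma$ with $\rho_x\le2^{-k}\sigma$ for all $x$.
\end{definition}

\begin{definition}
A function $\Ext:\zo^n\times\zo^d\to\zo^m$ is a \emph{quantum-proof strong $(k,\eps)$ extractor} if $(\Ext(X,Y),Y,E)\approx_\eps(U_m,Y,E)$ whenever $H_{\min}(X|E)\ge k$ and $Y$ is uniform and independent of $(X,E)$.
\end{definition}

\subsection{Non-malleable extractors and privacy amplification}

An active adversary can measure her state in order to choose a new seed. The following definition \cite{CV16,ACLV19} allows this.

\begin{definition}
A function $\nmExt:\zo^n\times\zo^d\to\zo^m$ is a \emph{quantum-proof $(k,\eps)$ non-malleable extractor} if the following holds for all $X,E,Y$ as above. Let a quantum channel controlled by $Y$ turn $E$ into a register $E'$ and a classical string $Y'\ne Y$. Then
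\[(\nmExt(X,Y),\nmExt(X,Y'),Y,Y',E')\approx_\eps(U_m,\nmExt(X,Y'),Y,Y',E').\]
\end{definition}

A privacy amplification protocol has \emph{security parameter} $s$ if its error is $2^{-s}$. Its \emph{entropy loss} is $k$ minus the key length. Dodis and Wichs \cite{DW09} showed that below entropy rate $1/2$ one needs two rounds and entropy loss $\Omega(s)$. They also showed that a non-malleable extractor gives a two-round protocol.

\paragraph{Classical adversaries.}
Most modern constructions use a correlation breaker with advice \cite{Coh15,CGL16}. Li \cite{Li19} observed that the steps of a correlation breaker can \emph{recycle} one source, since each step exposes only a few short strings. He thereby reached entropy $O(\log\log n+\log(1/\eps))$, and entropy loss $O(s+\log\log n)$ for all $s$ up to $\Omega(k)$. He later made the seed length optimal too, using sum-product estimates \cite{Li23}. Neither paper treats quantum side information.

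\paragraph{Quantum adversaries.}
Cohen and Vidick \cite{CV16} extended the reduction of \cite{DW09} to this setting, but the analysis of their extractor had a gap. The first quantum-proof non-malleable extractor is due to Aggarwal, Chung, Lin and Vidick \cite{ACLV19}. It needs $k>n/2$ and a seed of length $\Omega(n)$. Boddu, Jain and Kapshikar \cite{BJK21} gave a sound quantum analysis of alternating extraction by viewing it as a communication protocol. They obtained seed length and entropy $O(\log^7(n/\eps))$ with $k/4$ output bits, and a two-round protocol that extracts almost $k/2$ bits. To our knowledge these are the best results to date. In particular, it has been open whether a secret of entropy $k\le n/2$ can give error $2^{-\Omega(k)}$ in two rounds.

There is a similar gap for non-malleable codes \cite{DPW10} in the $2$-split-state model. Classically, constant rate and exponentially small error can be achieved together \cite{Li23}. Against entangled tampering, the known codes of length $n$ have error $2^{-n^{\Omega(1)}}$ \cite{ABJ24,BBJ23}. This includes the recent code of Boddu \cite{Bod26}, whose rate approaches $1/5$.

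\subsection{Our Results}

Throughout, $n\ge4$ and $0<\eps\le1/2$, and explicit means computable in polynomial time.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that for all $n,m,\eps$ and $k\ge C(m+\log\log n+\log(1/\eps))$, there is an explicit quantum-proof $(k,\eps)$ non-malleable extractor $\zo^n\times\zo^d\to\zo^m$ with $d=O(m+\log(n/\eps))$.
\end{theorem}

The entropy requirement matches the classical lower bounds \cite{RT00,GS20} up to a constant factor. So does the seed length when $k\le n/2$ and $m=O(\log(n/\eps))$, which covers the output length needed for privacy amplification. For longer outputs we can match the seed length of any ordinary extractor.

\begin{theorem}\label{thm:long}
Suppose there is an explicit quantum-proof strong $(k_0,\eps)$ extractor $\zo^n\times\zo^{d_0}\to\zo^m$. Then there is an explicit quantum-proof $(k,O(\eps))$ non-malleable extractor with $m$ output bits, seed length $O(d_0+\log(n/\eps))$, and $k=k_0+m+O(d_0+\log\log n+\log(1/\eps))$.
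\end{theorem}

With the extractor of \cite{DPVR12}, this gives seed length $d=O(\log^2(n/\eps)\log k)$ and $k/2-O(d)$ output bits. Next is privacy amplification.

\begin{theorem}\label{thm:pa}
There is a constant $C$ such that for all $n,s$ and $k\ge C(s+\log\log n)$, there is an explicit two-round privacy amplification protocol against active quantum adversaries with error $2^{-s}$ and entropy loss $O(s+\log\log n)$.

More generally, every explicit quantum-proof strong $(k_0,2^{-s})$ extractor with seed length $d_0$ gives a two-round protocol with the same output length, error $O(2^{-s})$, entropy requirement $k_0+O(s+\log d_0+\log\log n)$, and communication $d_0+O(s+\log(nd_0))$.
\end{theorem}

Thus an active adversary costs only an additive overhead compared with a passive one. For $s=\Omega(k)$, the extractor of \cite{TSSR11} gives the stated entropy loss with communication $O(s+\log n)$. Finally, we have the following codes, whose rate is a small constant.

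\begin{theorem}\label{thm:code}
For every $m$ there is a non-malleable code against entangled $2$-split-state tampering with efficient encoding and decoding, message length $m$, block length $O(m)$, and error $O(2^{-m})$.
\end{theorem}

\subsection{Overview of The Constructions and Techniques}

Let $s\approx\log(1/\eps)$. Following \cite{CGL16}, we first compute an advice string $\gamma$ of $O(s)$ bits that differs from its tampered version $\gamma'$. The difficulty is to turn this difference into independence using only $O(s)$ bits of entropy. Alternating extraction spends $\Omega(s)$ bits in every step, and the known ways of processing $s$ advice bits with it take a growing number of steps. We do not know how to make the sum-product argument of \cite{Li23} work with entanglement, so we take a different route.

\paragraph{Advice as a schedule.}
View the two sources as Alice and Bob. They run a protocol with $\Theta(s)$ messages, each of \emph{constant} length. The advice determines the schedule, that is, who sends each bit. The tampered execution follows the schedule of $\gamma'$, and this is the only fact about it that we use. We encode the advice with a deletion code. Then, however the two schedules are aligned, $\Omega(s)$ of the real exchanges get too little communication to be imitated. Each of them should cost the adversary a constant factor in success probability.

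Schedules as a source of non-malleability go back to \cite{DDN91}, and tags with opposing lengths to \cite{PR05}. Edit distance codes were used for many-round privacy amplification in \cite{CKOR10}.

\paragraph{Recycling at every scale.}
The adversary must be prevented from working on the exchanges out of order, so the inputs to later exchanges must depend on earlier messages. We cut the protocol into $16$ parts, extract the inputs of each part using the previous transcript as the seed, and recurse. If each part used a separate piece of the source, the input would grow by a constant factor at each of $\Theta(\log s)$ levels.

Here we use the recycling idea of \cite{Li19}, which has its roots in \cite{Nis92,NZ96}. A finished part exposes only its transcript, which is much shorter than its input. So two pieces of the source, used alternately, serve all $16$ parts. The input length then satisfies roughly $N(s)=4N(s/16)+O(s)$, and is linear. Combining recycling with a recursion was suggested as a direction in \cite{Li19}.

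\paragraph{Multiplying the costs.}
Consider the first moment at which the input of the next part stops looking uniform. We show that at this moment one party can guess the current transcript. This may happen on an event of small probability $2^{-t}$. In that case the party has only a list of about $2^t$ guesses, and conditioning on the event costs the next input $t$ bits of entropy. Our induction hypothesis charges a factor $2^{t/2}$ for each of these two defects, and the probability $2^{-t}$ cancels both.

\paragraph{Entanglement.}
Each party is described by positive semidefinite matrices, and probabilities are their trace inner products (compare \cite{JSWZ13}). Every entropy condition we maintain is a matrix inequality about one party alone. Conditioning is replaced by maps $M\mapsto FMF^\dagger$, which preserve such inequalities.

\medskip\noindent{\bf Organization.}
Section~\ref{sec:prelim} has preliminaries, and Section~\ref{sec:cond} builds the condenser used for recycling. Section~\ref{sec:prot} constructs the protocols, and Section~\ref{sec:cb} turns them into a correlation breaker. The extractors are in Section~\ref{sec:nm}, the applications in Section~\ref{sec:app}, and open problems in Section~\ref{sec:open}.

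\section{Preliminaries}\label{sec:prelim}

Logarithms are binary, and $|x|$ is the length of a string $x$. Short strings are padded with zeros when used as seeds, advice or field elements. Quantum systems have arbitrary finite dimension, and no bound depends on the dimension.

\subsection{Matrices}

For Hermitian matrices, $M\le M'$ means that $M'-M$ is positive semidefinite (PSD), and $M_+$ is the positive part of $M$. Put
\[\ip{M}{M'}=\Tr(MM'),\qquad F\star M=FMF^\dagger .\]
On PSD matrices the inner product is nonnegative and monotone in each argument, and $M\mapsto F\star M$ preserves the order. For PSD $M,M'$ we have
\begin{equation}\label{eq:basic}
(F_1\pm F_2)\star M\le2F_1\star M+2F_2\star M,\qquad
\ip{F\star M}{F'\star M'}=\|M^{1/2}F^\dagger F'M'^{1/2}\|_2^2 .
\end{equation}
The second identity and Cauchy--Schwarz give
\begin{equation}\label{eq:split}
\sum_{i=1}^pF_i^\dagger F_i'=I\quad\Longrightarrow\quad\ip{M}{M'}\le p\sum_{i=1}^p\ip{F_i\star M}{F_i'\star M'} .
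\end{equation}
The next lemma is a variant of the smoothing in \cite{DR09}. We call its matrix $G$ a \emph{filter}.

\begin{lemma}\label{lem:filter}
Let $0\le M\le\lambda R+\Delta$, where $\lambda>0$, $R>0$ and $\Delta\ge0$. Put $G=\lambda R(\lambda R+\Delta)^{-1}$. Then $G\star M\le\lambda R$, $(I-G)\star M\le\Delta$, and $G\star R\le R$.
\end{lemma}
\begin{proof}
Let $S=\lambda R+\Delta$. If $0\le P\le S$ then $(PS^{-1})\star S=PS^{-1}P\le P$. Take $P=\lambda R$ and $P=\Delta$, and use $M\le S$ and $\lambda R\le S$.
\end{proof}

\subsection{Prerequisites from Previous Work}

\begin{theorem}[\cite{TSSR11,DPVR12}]\label{thm:ext}
For all $n,m$ and $\delta\le1/2$, there are explicit quantum-proof strong $(m+O(\log(1/\delta)),\delta)$ extractors from $n$ bits to $m$ bits with seed length (a) $O(m+\log(n/\delta))$, and (b) $O(\log^2(n/\delta)\log(2m))$.
\end{theorem}

\begin{theorem}[\cite{GW17}]\label{thm:del}
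There is a constant $Q$ such that for every $s$ there is an explicit code $\zo^s\to[Q]^T$, with $T$ a power of $16$ and $s\le T=O(s)$, in which distinct codewords have no common subsequence longer than $T/80$.
\end{theorem}

Theorem 3.1 of \cite{GW17} gives, for every constant $\eta>0$, explicit codes of constant rate and alphabet size that correct a $1-\eta$ fraction of deletions. To get the form above, take $\eta=1/2480$ and repeat each codeword cyclically up to the next power of $16$. This multiplies the length of a longest common subsequence by at most $31$.

\section{Matrix Condensers}\label{sec:cond}

We need functions for which the bad part of the output is small even when \emph{summed} over all seeds.

\begin{definition}
Let $h:\zo^N\times\mathcal V\to\zo^m$ be such that $h(U_N,v)$ is uniform for every $v$. We call $h$ a \emph{$(D,\lambda,K)$ condenser} if the following holds. For every $R>0$ and all PSD $\mu(z)$ with $\sum_z\mu(z)\le R$ and $\mu(z)\le2^{D-N}R$, there are PSD $\Delta(v,c)$ with
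\[\sum_{z:\,h(z,v)=c}\mu(z)\le\lambda2^{-m}R+\Delta(v,c)\quad\text{for all }v,c,\qquad\sum_{v,c}\Delta(v,c)\le KR .\]
\end{definition}

We use the moment method, as Raz \cite{Raz05} does for classical extractors with weak seeds.

\begin{lemma}\label{lem:moment}
Let $X_v$ be finitely many independent Hermitian random matrices with mean zero, $\|X_v\|\le\tau$ and $\sum_v\E X_v^2\le\tau^2I$. Then $\E(\sum_vX_v)^q\le(2q\tau)^qI$ for even $q\ge2$.
\end{lemma}
\begin{proof}
Write a vector-valued function of the $X_v$ in its orthogonal Efron--Stein decomposition $f=\sum_Jf_J$. Here $f_J$ depends only on the variables in $J$ and has mean zero in each of them. Multiplication by $X=\sum_vX_v$ equals $X^++X^0+X^-$, where
\[(X^+f)_J=\sum_{v\in J}X_vf_{J\setminus v},\qquad(X^0f)_J=\sum_{v\in J}(X_vf_J)_J ,\]
and $X^-$ is the adjoint of $X^+$. Suppose $f_J=0$ for $|J|\ge q/2$. In the $L^2$ norm, $\|X^0f\|\le(q/2)\tau\|f\|$. By Cauchy--Schwarz and independence,
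\[\|X^+f\|^2\le\frac q2\sum_J\sum_{v\notin J}\|X_vf_J\|^2\le\frac q2\tau^2\|f\|^2 ,\]
and the same bound holds for $X^-$ by duality. Hence $\|Xf\|\le2q\tau\|f\|$. Applying this $q/2$ times, starting from a constant unit vector $\phi$, gives $\E\,\phi^\dagger X^q\phi=\|X^{q/2}\phi\|^2\le(2q\tau)^q$.
\end{proof}

\begin{lemma}\label{lem:hash}
Let $q\ge2$ be even. If the values $h(z,v)$, $v\in\mathcal V$, are uniform and $q$-wise independent for uniform $z$, then $h$ is a $(D,2,4q^22^{2D/q})$ condenser.
\end{lemma}
\begin{proof}
Conjugating by $R^{-1/2}$, assume $R=I$. Let $K=4q^22^{2D/q}$ and $H_{v,c}=\sum_{z:h(z,v)=c}\mu(z)-2^{1-m}I$. Consider the matrices that dominate some sum $\sum\Delta(v,c)$ with $\Delta(v,c)\ge0$ and $\Delta(v,c)\ge H_{v,c}$. They form a closed convex set that is closed upwards.

If $KI$ is not in this set, there is a PSD $\sigma$ with $\ip{\sigma}{\sum\Delta(v,c)}>K\Tr\sigma$ for all such sums. The separation is strict, so we may take $\sigma>0$. The choice $\Delta(v,c)=\sigma^{-1/2}\star(\sigma^{1/2}\star H_{v,c})_+$ then gives $\sum_{v,c}\Tr(\sigma^{1/2}\star H_{v,c})_+>K\Tr\sigma$. So it suffices to prove
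\begin{equation}\label{eq:dual}
\sum_{v,c}\ip{T_{v,c}}{\sigma^{1/2}\star H_{v,c}}\le K\Tr\sigma\qquad\text{whenever }0\le T_{v,c}\le I .
\end{equation}

Put $\rho(z)=\sigma^{1/2}\star\mu(z)$, $S(z)=\sum_vT_{v,h(z,v)}$, $\bar S=\E_zS(z)$ and $W=(\bar S+KI)^{1/2}$. The matrices $W^{-1}\star T_{v,h(z,v)}$ lie between $0$ and $I/K$, and their means sum to at most $I$. Their centered sum is $X(z)=W^{-1}\star(S(z)-\bar S)$. Its $q$-th moment is the same as under full independence, so Lemma~\ref{lem:moment} with $\tau=K^{-1/2}$ gives $\E X^q\le2^{-D}I$.

Let $\omega=W\star\sigma$. Then $\sum_zW\star\rho(z)\le\omega$ and $W\star\rho(z)\le2^{D-N}\omega$. H\"older's inequality, taken over $z$ and an eigenbasis of $X(z)$, gives
\[\sum_z\ip{\rho(z)}{S(z)-\bar S}=\sum_z\ip{W\star\rho(z)}{X(z)}\le(\Tr\omega)^{1-1/q}\big(2^D\ip{\omega}{\E X^q}\big)^{1/q}\le\Tr\omega .\]
Now $\Tr\omega=\ip{\sigma}{\bar S}+K\Tr\sigma$ and $\sum_z\rho(z)\le\sigma$. Hence $\sum_z\ip{\rho(z)}{S(z)}-2\ip{\sigma}{\bar S}\le K\Tr\sigma$, which is \eqref{eq:dual}.
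\end{proof}

For an integer $D\ge1$ we may replace $q$ by $\min(q,2D)$. So the last parameter can also be taken to be $K(q,D)=32D^22^{2D/q}$.

A polynomial with $q$ coefficients in $\F_{2^m}$ satisfies the lemma, but takes $qm$ bits. We separate $q$ from $m$ by composing two such functions, as in block source extraction \cite{NZ96}.

\begin{lemma}\label{lem:cond}
For positive integers $d,m,D$ and even $q\ge2$, put $\rho=d+D+6$. There is an explicit $(D,8,3K(q,D))$ condenser with $d$-bit seeds, $m$ output bits, and input length $q\rho+2\max(m,\rho)$.
\end{lemma}
\begin{proof}
Write $z=(z_1,z_2)$. Read $z_1$ as a polynomial of degree less than $q$ over $\F_{2^\rho}$. Read $z_2$ as an affine function over $\F_{2^{\max(m,\rho)}}$, with values cut to $m$ bits. Let $h(z,v)=z_2(z_1(v))$.

Put $R(z_2)=\sum_{z_1}\mu(z_1,z_2)+2^{-|z_2|}R$. Then $\mu(z_1,z_2)\le2^{D-|z_1|}R(z_2)$, $\sum R(z_2)\le2R$, and $R(z_2)\le2^{D-|z_2|}\cdot2R$. Lemma~\ref{lem:hash}, applied to $z_1$ and then to $z_2$, gives
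\begin{align*}
\sum_{z_1:\,z_1(v)=u}\mu(z_1,z_2)&\le2^{1-\rho}R(z_2)+\Delta_1(z_2,v,u),&\sum_{v,u}\Delta_1(z_2,v,u)&\le K(q,D)R(z_2),\\
\sum_{z_2:\,z_2(u)=c}R(z_2)&\le4\cdot2^{-m}R+\Delta_2(u,c),&\sum_{u,c}\Delta_2(u,c)&\le2^{D+5}R .
\end{align*}
So we can take $\Delta(v,c)=\sum_{(z_2,u):z_2(u)=c}\Delta_1(z_2,v,u)+2^{1-\rho}\sum_u\Delta_2(u,c)$. These matrices sum to at most $(2K(q,D)+1)R$.
\end{proof}

\section{Protocols with Incompatible Schedules}\label{sec:prot}

A \emph{schedule} is a word $S$ over $\{\sA,\sB\}$. Its $i$-th letter says whether Alice or Bob sends the $i$-th bit. Each protocol $\Pi$ below is deterministic, has two $N$-bit inputs, and has a fixed schedule $\sch(\Pi)$. Its transcript is $\Pi(x,y)$. An input is \emph{consistent} with a string $v$ if each of its owner's bits in $v$ is the correct reply to the preceding bits. Thus $\Pi(x,y)=v$ exactly when $x$ and $y$ are both consistent with $v$.

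\begin{definition}
A \emph{strategy} of Alice for $S$ is a family of PSD matrices $\mu(x,r)$, for $x\in\zo^N$ and $|r|\le|S|$, such that
\begin{itemize}
\item $\mu(x,r0)+\mu(x,r1)\le\mu(x,r)$ if letter $|r|+1$ of $S$ is $\sA$, and
\item $\mu(x,r0)\le\mu(x,r)$ and $\mu(x,r1)\le\mu(x,r)$ if it is $\sB$.
\end{itemize}
It has \emph{reference} $\alpha>0$ and \emph{deficiency} $a\ge0$ if $\sum_x\mu(x,\emptyset)\le\alpha$ and $\mu(x,\emptyset)\le2^{a-N}\alpha$ for all $x$. A \emph{list of size} $L\ge1$ is a family $0\le\mu(x,r;p)\le\mu(x,r)$, for $|r|=|S|$, with $\sum_p\mu(x,r;p)\le L\mu(x,r)$. The definitions for Bob are symmetric, and we write $\nu,\beta,a'$ for his data.

If Alice holds the list, the \emph{payoff} for guessing $\Pi$ is
\[\sum_{x,y}\sum_{|r|=|S|}\ip{\mu(x,r;\Pi(x,y))}{\nu(y,r)},\]
and symmetrically if Bob holds it. Let $\val(\Pi,S)$ be the least $\lambda$ such that every payoff is at most $\lambda\,(2^{a+a'}L)^{1/2}\ip\alpha\beta$.
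\end{definition}

Sums of strategies are strategies. If we fix a prefix $r$ and apply a map $F_x\star$ to all matrices $\mu(x,rr')$, we get a strategy for the rest of $S$, and lists remain lists of the same size. By induction on $|S|$,
\begin{equation}\label{eq:mass}
\sum_{|r|=|S|}\ip{\mu(x,r)}{\nu(y,r)}\le\ip{\mu(x,\emptyset)}{\nu(y,\emptyset)} .
\end{equation}
So a payoff is at most $\ip\alpha\beta$, and $\val\le1$. Taking a geometric mean with this bound gives
\begin{equation}\label{eq:geo}
\text{payoff}\le\delta\,2^{a+a'}L\ip\alpha\beta\quad\Longrightarrow\quad\text{payoff}\le\sqrt\delta\,(2^{a+a'}L)^{1/2}\ip\alpha\beta .
\end{equation}
This section proves the following theorem.

\begin{theorem}\label{thm:prot}
For every $s$ there are explicit protocols $\Pi_\gamma$, $\gamma\in\zo^s$, with a common input length $N$, $s\le N=O(s)$, and transcripts of length $O(s)$, such that $\val(\Pi_\gamma,\sch(\Pi_{\gamma'}))\le2^{-s}$ whenever $\gamma\ne\gamma'$.
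\end{theorem}

\subsection{The recursive construction}

Let $Q$ be the constant from Theorem~\ref{thm:del}. Let $b$ be a large integer constant and $q$ a large even constant, both chosen in Section~\ref{sec:words}. Put
\[M=256^Q,\qquad\ell_t=16b\,(100M)^t\quad(0\le t\le Q),\qquad\Lambda=24M\ell_Q .\]
We call the $\ell_t$ \emph{widths}. The ratio $\Lambda/b$ does not depend on $b$.

\begin{construction}\label{con:prot}
Fix a depth $J$. For $0\le j\le J$ and a word $\sigma$ of $16^j$ widths, we define a protocol $\Pi_\sigma$ on inputs of $N_j$ bits. The first $\Lambda16^j$ bits of an input are its \emph{pad}.
\begin{enumerate}
\item For $j=0$ and $\sigma=\ell$, the protocol is an \emph{atom}, and $N_0=\Lambda+\ell_Q2^{\ell_Q}$. Alice reads $p_1,p_2\in\zo^\ell$ from her pad, and the table of a function $f:\zo^\ell\to\zo^\ell$ from her other bits. Bob reads $p_1',p_2',f'$ likewise. Alice sends $p_1$. Bob sends $p_1'$ and $f'(p_1)\oplus p_2'$. Alice sends $f(p_1')\oplus p_2$. The schedule is $\sA^\ell\sB^{2\ell}\sA^\ell$.

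\item For $j\ge1$, put $d=\Lambda16^j$ and $q_j=2^{J-j}q$. Let $h$ be the condenser of Lemma~\ref{lem:cond} with seed length $d$, output length $N_{j-1}$, $D=8^{16}d$, and independence $q_j$. An input consists of a pad, cut into equal pieces $\pi_1,\dots,\pi_{16}$, and two inputs $z_0,z_1$ of $h$. Cut $\sigma$ into equal pieces $\sigma_1,\dots,\sigma_{16}$, and let $v_0=0$. For $i=1,\dots,16$, each party computes from its own input
\[c_i=h(z_{i\bmod2},v_{i-1})\oplus(\pi_i\circ0\cdots0) .\]
The parties then run $\Pi_{\sigma_i}$ on these strings, and $v_i$ is the transcript.
\end{enumerate}
\end{construction}

By induction, every bit sent is the XOR of a new pad bit with a function of the earlier messages and the sender's non-pad bits. Each party sends half of the bits. Therefore
\begin{equation}\label{eq:pad}
\text{exactly a }2^{-|v|/2}\text{ fraction of a party's inputs is consistent with a given full transcript }v .
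\end{equation}

Call a schedule \emph{weak} for $\ell$ if it is shorter than $\Lambda$ and one of the two letters occurs in it fewer than $\ell/4$ times. Consider a partition of $S$ into $|\sigma|$ consecutive intervals, possibly empty, and count the $i$ for which the $i$-th interval is weak for the $i$-th width of $\sigma$. Let $\cost(\sigma,S)$ be the minimum of this count over all partitions. Then $\cost(\sigma,S)=0$ if $|S|\ge\Lambda|\sigma|$, and
\begin{equation}\label{eq:cost}
\cost(\sigma,S)\le|\sigma|,\qquad\cost(\sigma'\sigma'',S'S'')\le\cost(\sigma',S')+\cost(\sigma'',S'') .
\end{equation}

\begin{lemma}\label{lem:atom}
If $b$ is large enough and $S$ is weak for $\ell$, then $\val(\Pi_\ell,S)\le2^{-b}$.
\end{lemma}
\begin{proof}
Replace $\alpha,\beta$ by $2^a\alpha,2^{a'}\beta$ and divide the list by $L$. By \eqref{eq:geo}, it suffices to bound the payoff by $2^{-\ell/2}\ip\alpha\beta$ when $a=a'=0$ and $L=1$. Up to the order of its strings, the transcript is symmetric in the parties. So assume that $\sB$ is the rare letter. Then, for $|r|=|S|$, we have $\sum_{x,r}\mu(x,r)\le2^{\ell/4}\alpha$ and $\nu(y,r)\le2^{-N_0}\beta$.

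If Alice holds the list, \eqref{eq:pad} bounds the payoff by $2^{-2\ell}2^{\ell/4}\ip\alpha\beta$.

Suppose Bob holds it. Let $R_r=\sum_x\mu(x,r)+2^{-|S|}\alpha$, so that $\mu(x,r)\le2^{\Lambda-N_0}R_r$. By Lemma~\ref{lem:hash} with independence $2\Lambda$, the map $(x,u)\mapsto f(u)\oplus p_2$ is a $(\Lambda,2,32\Lambda^2)$ condenser. Let $\Delta_r$ be its matrices for $\mu(\cdot,r)$. For all $y,r,p$,
\[\sum_{x:\,\Pi_\ell(x,y)=p}\mu(x,r)\le2^{1-\ell}R_r+\sum_c\Delta_r(p_1'(y),c) .\]
Also $\sum_p\nu(y,r;p)\le2^{-N_0}\beta$, and $p_1'(y)$ is uniform for uniform $y$. So the payoff is at most
\[(2+32\Lambda^2)2^{-\ell}\sum_r\ip{R_r}\beta\le(2+32\Lambda^2)2^{1-3\ell/4}\ip\alpha\beta .\]
This suffices, because $\ell\ge16b$ and $\Lambda=O(b)$.
\end{proof}

\subsection{Recycling the entropy}

\begin{lemma}\label{lem:rec}
There is an absolute constant $C_1$, independent of $b$ and $q$, with the following property. Let $\Xi_0=0$ and $\Xi_j=16\Xi_{j-1}+C_1(\sqrt{\Lambda16^j}+\Lambda16^j/q_j)$. For every word $\sigma$ of length $16^j$ and every $S$,
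\[\val(\Pi_\sigma,S)\le2^{\Xi_j-b\cdot\cost(\sigma,S)} .\]
\end{lemma}

\begin{proof}
We use induction on $j$. Lemma~\ref{lem:atom} gives the case $j=0$. Let $j\ge1$, use the notation of Construction~\ref{con:prot}, and put
\[m=N_{j-1},\qquad D_i=8^id,\qquad\theta=2^{-b16^j},\qquad K=3K(q_j,D_{16}) .\]
We may assume $|S|<d$, since otherwise the cost is $0$. By \eqref{eq:pad}, the fraction of strings $c_i$ consistent with a given $v_i$ lies between $2^{-d}$ and $\theta^2$.

Fix a value of $v_{i-1}$, and consider the task of guessing $(v_i,\dots,v_{16})$. Call a strategy \emph{$i$-good with parameters $(\alpha,a)$}, where $a\ge0$, if for all $x$ and $c$,
\begin{equation}\label{eq:good}
\sum_x\mu(x,\emptyset)\le\alpha,\qquad\sum_{x:\,c_i=c}\mu(x,\emptyset)\le2^{a-m}\alpha,\qquad\mu(x,\emptyset)\le2^{D_i-N_j}\alpha .
\end{equation}
So $a$ is the deficiency of the current input $c_i$. The last condition says that the whole input still has enough entropy to be used again. Let $V_i(S)$ be the least $\lambda$ such that the payoff in this task is at most $\lambda(2^{a+a'}L)^{1/2}\ip\alpha\beta$, for every $v_{i-1}$ and every pair of $i$-good strategies. Then
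\begin{equation}\label{eq:easy}
\val(\Pi_\sigma,S)\le\max(\theta,V_1(S)),\qquad V_{16}(S)\le\val(\Pi_{\sigma_{16}},S),\qquad V_i(\emptyset)\le\theta .
\end{equation}
For the first bound, a strategy of deficiency $a\le D_1$ is $1$-good with the same $a$, since $c_1$ is uniform for uniform $x$. If a deficiency exceeds $D_1\ge2\log(1/\theta)$, the bound $\ip\alpha\beta$ suffices. For the second, add up the matrices of the inputs that have the same $c_{16}$. For the third, the party without the list has total matrix at most $2^{a+a'}\theta^2$ times its reference on the inputs consistent with any given $v_i$. Now apply \eqref{eq:geo}.

\begin{claim}\label{clm:step}
There is $H\ge1$ with $\log H=O(\sqrt d+d/q_j)$, with an absolute implied constant, such that for $i<16$ and $|S|<d$,
\[V_i(S)\le H\cdot\max\Big(\theta,\ \max_{S=S'S''}\val(\Pi_{\sigma_i},S')\,V_{i+1}(S'')\Big).\]
\end{claim}

The lemma follows by applying the claim $15$ times, together with \eqref{eq:cost}, \eqref{eq:easy} and the induction hypothesis. Indeed, $\theta\le2^{-b\cdot\cost(\sigma',S')}$ for every $S'$ and every subword $\sigma'$ of $\sigma$. We therefore get $\val(\Pi_\sigma,S)\le H^{15}2^{16\Xi_{j-1}-b\cdot\cost(\sigma,S)}$.
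\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:step}]
Fix $v_{i-1}$, two $i$-good strategies, and a list. Let $g=\lceil\sqrt d\rceil$ and $\Gamma=2^{g+5}$. Cut $S$ into $\bar k\le g$ nonempty chunks of length at most $g$. For $0\le k\le\bar k$, let $r_k$ be the prefix of $r$ that covers the first $k$ chunks. We describe Alice's side. In this proof, primes denote the same objects on Bob's side.

Write $x=(e,z)$, where $z=z_{(i+1)\bmod2}$ and $e$ is everything else. Then $c_i$ is a function of $e$, and it is uniform for uniform $e$. Given $e$ and $v_i=v$, the string $c_{i+1}$ is a fixed shift of $h(z,v)$. Let $\cA_v$ be the set of $e$ whose $c_i$ is consistent with $v$, and let $\cB_v$ be the same set for Bob.

\medskip\noindent\emph{Step 1: envelopes.}
Put $\mu(e,r)=\sum_z\mu(e,z,r)$ and define
\[R_0(e)=\mu(e,\emptyset)+2^{-|e|}\alpha,\qquad R_k(e,r_k)=\mu(e,r_k)+2^{-(|r_k|-|r_{k-1}|)}R_{k-1}(e,r_{k-1}) .\]
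By \eqref{eq:good} and induction on $k$,
\begin{equation}\label{eq:env}
2^{-d-|e|}\alpha\le R_k\le2^{D_i+1-|e|}\alpha,\qquad R_{k-1}\le2^gR_k,\qquad\mu(e,z,r_k)\le2^{D_i+d-|z|}R_k .
\end{equation}
Halving a matrix at every bit is a valid way to continue a strategy. Unrolling the recursion therefore shows that $R_k$ is the last layer of a strategy for the first $k$ chunks, whose initial matrices are $(k+1)\mu(e,\emptyset)+2^{-|e|}\alpha$. Add up its matrices over the $e$ with the same $c_i$. The result is a strategy on the inputs of $\Pi_{\sigma_i}$, with reference $(g+2)\alpha$ and deficiency $a$.

\medskip\noindent\emph{Step 2: filters.}
Fix $e$ and $r_k$, and let $\mu_k(v,c)=\sum_{z:h(z,v)=c}\mu(e,z,r_k)$. Since $D_i+d\le D_{16}$, the condenser property gives
\[\mu_k(v,c)\le8\cdot2^{-m}R_k+\Delta_k(v,c),\qquad\sum_{v,c}\Delta_k(v,c)\le KR_k .\]
Let $G_k$ be the filter of Lemma~\ref{lem:filter} for this inequality. It depends on $(e,r_k,v,c)$, and with $c=h(z,v)$ we regard it as a function of $(x,r_k,v)$. Put $F_0=I-G_0$, and for $k\ge1$ put
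\[F_k=G_{k-1}-G_k=(I-G_k)-(I-G_{k-1}) .\]
Informally, $F_k$ selects the part on which $c_{i+1}$ stops being uniform during chunk $k$.

Let $\Phi$ be $G_k$, or, when $k\ge1$, one of $G_{k-1}$ and $F_k$. We have $\mu(e,z,r_k)\le\mu(e,z,r_{k-1})$. So Lemma~\ref{lem:filter}, \eqref{eq:basic} and \eqref{eq:env} give
\begin{equation}\label{eq:P12}
\Phi\star\mu_k(v,c)\le\Gamma2^{-m}R_k,\qquad\Phi\star\mu(e,z,r_k)\le\Gamma2^{D_i+d-|z|}R_k .
\end{equation}
Using the second expression for $F_k$ in the same way, we get for all $k\ge0$
\begin{equation}\label{eq:P3}
\sum_{v,c}F_k\star\mu_k(v,c)\le\Gamma KR_k .
\end{equation}

\medskip\noindent\emph{Step 3: sorting by mass.}
Let $k\ge1$ and $Y_v=\Gamma^{-1}R_k^{-1/2}\star\sum_cF_k\star\mu_k(v,c)$. Then $Y_v\le I$ by \eqref{eq:P12}, and $\sum_vY_v\le KI$ by \eqref{eq:P3}. For $0\le t<d$, let $P_{v,t}$ be the spectral projector of $Y_v$ for the interval $(2^{-t-1},2^{-t}]$. Let $P_{v,d}$ be the projector for $[0,2^{-d}]$. Define
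\[F_{k,t}=R_k^{1/2}P_{v,t}R_k^{-1/2}F_k,\qquad T_t(e,r_k;v)=\tfrac12R_k^{1/2}(P_{v,t}+2^{-d}I)R_k^{1/2} .\]
Then $\sum_tF_{k,t}=F_k$. Also $\sum_vP_{v,t}\le2^{t+1}KI$, where for $t=d$ we use that there are at most $2^d$ values of $v$. Hence $T_t$ is a list of size $2^{t+1}K$ for the strategy $R_k$.

Now fix $r_k$ and $v$. Keep only the inputs with $e\in\cA_v$, and apply a map $\Phi\star$ to all matrices that extend $r_k$. This gives a strategy for the remaining chunks. We claim that it is $(i+1)$-good for $v_i=v$, with parameters
\begin{align*}
(\bar\alpha,0),\quad\bar\alpha&=\Gamma\sum_{e\in\cA_v}R_k(e,r_k),&&\text{if }\Phi=G_k\ (k\ge0)\text{ or }\Phi=G_{k-1},\\
(\alpha_t,t),\quad\alpha_t&=2^{1-t}\Gamma\sum_{e\in\cA_v}T_t(e,r_k;v),&&\text{if }\Phi=F_{k,t}.
\end{align*}
In the first case, the first two conditions of \eqref{eq:good} follow from \eqref{eq:P12}. In the second case, $P_{v,t}Y_vP_{v,t}\le2^{-t}P_{v,t}$ gives the first condition. The second condition holds because \eqref{eq:P12} gives $F_{k,t}\star\mu_k(v,c)\le\Gamma2^{1-m}T_t$.

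It remains to check the third condition. In both cases, \eqref{eq:env} and \eqref{eq:P12} bound the initial matrix of each input by $\Gamma2^{2D_i+d+1-N_j}\alpha$. Both references are at least $\Gamma2^{-4d}\alpha$, because $\cA_v$ has density at least $2^{-d}$. Since $2D_i+5d+1\le D_{i+1}$, the condition holds. This is the point where the entropy is recycled: the loss is $O(d)$, and does not depend on the length $m$ of the string just used.

\medskip\noindent\emph{Step 4: combining the two sides.}
The following sum telescopes:
\[I=F_0^\dagger+G_0^\dagger F_0'+\sum_{k=1}^{\bar k}\sum_{t=0}^d\big(F_{k,t}^\dagger G_{k-1}'+G_k^\dagger F_{k,t}'\big)+G_{\bar k}^\dagger G_{\bar k}' .\]
Apply \eqref{eq:split} with this identity to each summand $(x,y,r)$ of the payoff, taking $v=v_i(x,y)$. The identity has $O(d^2)$ terms. So the payoff is at most $O(d^4)$ times the largest of the filtered payoffs given by these terms. We bound them in turn.

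\emph{The first two terms.} By \eqref{eq:mass}, the filtered payoff of the first term is at most
\[\sum_v\Big\langle\sum_{e,c}F_0\star\mu_0(v,c),\ \sum_{e'\in\cB_v}\nu(e',\emptyset)\Big\rangle .\]
The right argument is at most $\min(1,2^{a'}\theta^2)\beta\le2^{a'/2}\theta\beta$. By \eqref{eq:P3}, the left arguments sum to at most $2\Gamma K\alpha$. The second term is treated in the same way with the parties exchanged, using $\bar\alpha\le2\Gamma2^{a/2}\theta\alpha$ for $k=0$. Both are at most $4\Gamma^2K\theta\,2^{(a+a')/2}\ip\alpha\beta$.

\emph{The last term.} No communication remains. By Step 3 the filtered payoff is at most $V_{i+1}(\emptyset)L^{1/2}\sum_{r,v}\ip{\bar\alpha}{\bar\beta}$. The rectangles $\cA_v\times\cB_v$ are disjoint. So by Step 1, \eqref{eq:mass} and \eqref{eq:easy}, this is at most $\theta L^{1/2}\Gamma^2(g+2)^2\ip\alpha\beta$.

\emph{The middle terms.} Consider $F_{k,t}^\dagger G_{k-1}'$. The other kind is the same with the parties exchanged. Let $S'$ be the first $k$ chunks and $S''$ the rest. By Step 3 the filtered payoff is at most $V_{i+1}(S'')(2^tL)^{1/2}\sum_{r_k,v}\ip{\alpha_t}{\bar\beta}$. Moreover,
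\[\sum_{r_k,v}\ip{\alpha_t}{\bar\beta}=2^{1-t}\Gamma^2\sum_{e,e',r_k}\big\langle T_t(e,r_k;v_i(e,e')),\,R_k'(e',r_k)\big\rangle .\]
The last sum is the payoff for guessing $\Pi_{\sigma_i}$ with the strategies of Step 1 and the list $T_t$. Hence the filtered payoff is at most
\[V_{i+1}(S'')\,(2^tL)^{1/2}\cdot2^{1-t}\Gamma^2\cdot\val(\Pi_{\sigma_i},S')\,(2^{a+a'}2^{t+1}K)^{1/2}(g+2)^2\ip\alpha\beta ,\]
and the powers of $2^t$ cancel.

The claim follows with $H=O(d^5)\,\Gamma^2K$.
\end{proof}

\subsection{Choosing the words}\label{sec:words}

\begin{proof}[Proof of Theorem~\ref{thm:prot}]
For $t\in[Q]$ let $M_t=256^{Q+1-t}$. The \emph{block} of the symbol $t$ consists of $M_t$ copies of $\ell_t$ followed by $M-M_t$ copies of $\ell_0$. So a larger symbol has fewer but wider main atoms. Encode $\gamma$ by Theorem~\ref{thm:del}, and replace each symbol by its block. This gives a word $\sigma$ whose length $MT$ is a power $16^J$. Let $\Pi_\gamma=\Pi_\sigma$.

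Let $\gamma'\ne\gamma$ and $S=\sch(\Pi_{\gamma'})$. We show that $\cost(\sigma,S)\ge T/2$. The word $S$ is made of the schedules of $T$ blocks, which we call \emph{tampered blocks}. Fix a partition of $S$, and let $I_i$ be the union of the intervals assigned to the $i$-th block of $\sigma$. If $I_i$ meets six or more tampered blocks, then it contains four of them. This happens for at most $T/4$ indices $i$.

Call $i$ \emph{matched} if $I_i$ meets at most five tampered blocks and none of its intervals is weak for the corresponding width. Let such an $i$ have symbol $t$. Then $|I_i|\le20M\ell_Q<\Lambda$, so each of its first $M_t$ intervals contains at least $\ell_t/4$ copies of each letter. Atoms of width less than $\ell_t$ contribute at most $20M\ell_{t-1}<\ell_t/4$ letters to $I_i$. So each of these intervals contains an $\sA$, and also a $\sB$ from an atom of width at least $\ell_t$. It therefore contains one of the two \emph{switches} $\sA\sB$, $\sB\sA$ of that atom.

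Tampered blocks with a symbol larger than $t$ supply at most $10M_t/256<M_t/2$ of these $M_t$ switches. Those with a smaller symbol supply none. Hence some tampered block with symbol $t$ supplies at least $M_t/10$, and we assign $i$ to it. That block has only $2M_t$ such switches, so it receives at most $20$ indices. Keeping one index for each block that receives any gives a common subsequence of the two codewords. So at most $20\cdot T/80=T/4$ indices are matched. Thus at least $T/2$ blocks of $\sigma$ have a weak interval.

Next, unrolling the recursion of Lemma~\ref{lem:rec} gives
\[\Xi_J=C_1MT\sum_{j=1}^J\Big(4^{-j}\sqrt\Lambda+\frac{\Lambda}{2^{J-j}q}\Big)\le C_1MT\Big(\sqrt\Lambda+\frac{2\Lambda}q\Big).\]
The numbers $C_1$, $M$ and $\Lambda/b$ do not depend on $b$ or $q$. So we can choose constants $q$ and $b\ge4$ for which Lemma~\ref{lem:atom} holds and $\Xi_J\le bT/4$. Then $\val(\Pi_\gamma,S)\le2^{-bT/4}\le2^{-s}$.

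Finally, Lemma~\ref{lem:cond} gives $N_j\le4N_{j-1}+O(2^{J-j}16^j)$. Therefore
\[N_J\le4^JN_0+O\Big(\sum_j8^{J-j}16^j\Big)=O(16^J)=O(s) .\]
The pad alone has at least $s$ bits, and the transcript has at most $4\ell_QMT=O(s)$ bits. The protocol evaluates $O(s)$ condensers on $O(s)$ bits each, so it is explicit.
\end{proof}

\section{Correlation Breaker with Advice}\label{sec:cb}

\subsection{Configurations and alternating extraction}

A \emph{configuration} consists of PSD matrices $\mu(u)$ and $\nu(\hat u)$, indexed by finitely many \emph{labels} of Alice and of Bob, and positive definite references $\alpha\ge\sum\mu(u)$ and $\beta\ge\sum\nu(\hat u)$. Its \emph{weight} is $\omega=\ip\alpha\beta$.

A \emph{variable} of Alice is a string-valued function $X$ of her label. We write $\mu[X=x]$ for the sum of $\mu(u)$ over the labels with $X=x$. The variable has \emph{entropy} $k$, and \emph{deficiency} $|X|-k$, if $\mu[X=x]\le2^{-k}\alpha$ for all $x$. It is \emph{uniform} if it has deficiency $0$. The same terms apply to Bob.

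A \emph{test} is a family $0\le\nu^u(\hat u)\le\nu(\hat u)$, and its \emph{value} is $\sum_{u,\hat u}\ip{\mu(u)}{\nu^u(\hat u)}$. A \emph{distinguisher} is a family $0\le\nu(\hat u;c,\zeta)\le\nu(\hat u)$ for $c,\zeta\in\zo^m$. If $Z,Z'\in\zo^m$ are functions of both labels, its \emph{advantage} on $(Z,Z')$ is
\[\sum_{u,\hat u}\Big\langle\mu(u),\ \nu(\hat u;Z,Z')-2^{-m}\sum_c\nu(\hat u;c,Z')\Big\rangle .\]
This is a difference of two test values. Whenever we filter Bob's matrices, we filter tests and distinguishers with them. The next two lemmas also hold with the parties exchanged.

\begin{lemma}\label{lem:ops}
Consider a configuration of weight $\omega$.
\begin{enumerate}
\item[(a)] We can \emph{reveal} an $l$-bit variable $W$ of Bob, splitting the configuration into one configuration for each value of $W$. The total weight is at most $2\omega$, test values add up, and each variable of Bob loses at most $l$ bits of entropy.
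\item[(b)] Suppose that for each pair of labels we replace $\mu(u)$ by $G\star\mu(u)$, where $G$ may depend on both labels. If $\sum_{u,\hat u}\ip{(I-G)\star\mu(u)}{\nu(\hat u)}\le\delta\omega$, then each test value changes by at most $(2\sqrt\delta+\delta)\omega$.
\item[(c)] Let a variable $X$ of Alice have entropy $k+1\le|X|$, and let $\Ext$ be a quantum-proof strong $(k,\delta)$ extractor with $m$ output bits. Then there are PSD $\Delta(w,c)$ with $\mu[\Ext(X,w)=c]\le2^{-m}\alpha+\Delta(w,c)$ and $\E_w\sum_c\ip{\Delta(w,c)}\beta\le\delta\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), use the references $\nu[W=w]+2^{-l}\beta$.

For (b), a test value is the squared norm of the vector of all products $\mu(u)^{1/2}\nu^u(\hat u)^{1/2}$. This vector has norm at most $\sqrt\omega$. By \eqref{eq:basic}, it moves by at most $\sqrt{\delta\omega}$.

For (c), put $\mu^+(x)=\mu[X=x]+2^{-|X|}(\alpha-\sum_u\mu(u))$. These matrices sum to $\alpha$ and are at most $2^{-k}\alpha$. So $\rho_x=\omega^{-1}\beta^{1/2}\star\mu^+(x)$ defines a state of min-entropy at least $k$. Take
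\[\Delta(w,c)=\beta^{-1/2}\star\big(\beta^{1/2}\star(\mu^+[\Ext(X,w)=c]-2^{-m}\alpha)\big)_+ .\]
Then $\E_w\sum_c\ip{\Delta(w,c)}\beta$ is $\omega$ times the trace distance bounded by the extractor property.
\end{proof}

The following lemma is one step of alternating extraction.

\begin{lemma}\label{lem:round}
Let $W,W'$ be $l$-bit variables of Bob, with $W$ uniform. For each $w$, let $Z_w$ be an $m$-bit variable of Alice. Suppose there are PSD $\Delta(w,c)$ with
\[\mu[Z_w=c]\le2^{1-m}\alpha+\Delta(w,c),\qquad\E_w\sum_c\ip{\Delta(w,c)}\beta\le\delta\omega,\qquad\delta\le1 .\]
Then we can pass to configurations indexed by the values $(w,w')$ of $(W,W')$, of total weight at most $4\omega$, in each of which $Z_w$ is uniform. Total test values change by at most $3\sqrt\delta\,\omega$. Alice's variables lose at most $m$ bits of entropy, and Bob's lose at most $2l$.
\end{lemma}
\begin{proof}
Apply to Alice the filter $G$ of Lemma~\ref{lem:filter} for $(w,c)$, with $R=\alpha$, and give her the reference $2\alpha$. Then $Z_w$ is uniform. Since $G\star\alpha\le\alpha$ for each of the $2^m$ values of $c$, her other variables lose at most $m$ bits. Since $W$ is uniform, Lemma~\ref{lem:ops}(b) applies. Now reveal $(W,W')$.
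\end{proof}

\subsection{The correlation breaker}

From here on, primes denote tampered versions.

\begin{construction}\label{con:cb}
The ingredients are as follows.
\begin{itemize}
\item A parameter $s$, and a quantum-proof strong $(k_0,\eps_0)$ extractor $\Ext_0$ with more than $k_0$ input bits, seed length $d_0\le s$, and $m$ output bits.
\item The protocols of Theorem~\ref{thm:prot} with parameter $4s$. Let $N$ be their input length. Let $l=O(s)$, $l\ge s$, bound their transcript lengths.
\item An even constant $q_0\ge6l/s$.
\end{itemize}
Alice has an input $X$ of $\Ext_0$ and a string $A\in\zo^N$. Bob has a string $B\in\zo^N$ and a polynomial $H$ of degree less than $q_0$ over $\F_{2^l}$, whose values are cut to $d_0$ bits. For advice $\gamma\in\zo^s$, define
\[\acb(X,A;B,H;\gamma)=\Ext_0\big(X,\,H(\Pi_\gamma(A,B))\big).\]
\end{construction}

The strings $A,B,H$ all have length $O(s)$.

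\begin{lemma}\label{lem:cb}
There is a constant $C_2$ such that the following holds. In a configuration of weight $\omega$, let $X,A,X',A'$ be variables of Alice, and let $B,H,B',H'$ be variables of Bob. Suppose that $A$ and $(B,H)$ have deficiency at most $s$, and that $X$ has entropy $k_0+m+C_2s$. Then for fixed $\gamma\ne\gamma'$, every distinguisher has advantage $O(\eps_0+2^{-s})\omega$ on
\[\big(\acb(X,A;B,H;\gamma),\ \acb(X',A';B',H';\gamma')\big).\]
\end{lemma}
\begin{proof}
Let $S=\sch(\Pi_{\gamma'})$. Inside $\mu[\cdot]$ or $\nu[\cdot]$, write $r$ for the condition that $A'$, respectively $B'$, is consistent with $r$ in $\Pi_{\gamma'}$. Then $\mu[A=x,r]$ and $\nu[B=y,r]$ are strategies for $S$ of deficiency $s$.

We first make the seed of $\Ext_0$ uniform. For $|r|=|S|$ and $w'\in\zo^{d_0}$, put
\[R(y,r,w')=\nu[B=y,r,H'(r)=w']+2^{-|S|-d_0-N}\beta .\]
On these labels, $H$ has deficiency at most $s+|S|+d_0\le3l$ relative to $R(y,r,w')$. Lemma~\ref{lem:hash}, with $K=4q_0^22^{6l/q_0}=O(2^s)$, gives
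\begin{gather*}
\nu[B=y,r,H'(r)=w',H(v)=w]\le2^{1-d_0}R(y,r,w')+\Delta(y,r,w';v,w),\\
\sum_{v,w}\Delta(y,r,w';v,w)\le KR(y,r,w') .
\end{gather*}
For each pair of labels, apply the corresponding filter to Bob, with $r=\Pi_{\gamma'}(A',B')$ and $v=\Pi_\gamma(A,B)$. The sum in Lemma~\ref{lem:ops}(b) is at most
\[\sum_{x,y,r}\Big\langle\mu[A=x,r],\ \sum_{w',w}\Delta(y,r,w';\Pi_\gamma(x,y),w)\Big\rangle .\]
The matrices $K^{-1}\sum_{w',w}\Delta$ form a list of size $1$ for the strategy $\nu[B=y,r]+2^{-|r|-N}\beta$, which has reference $2\beta$ and deficiency $s$. By Theorem~\ref{thm:prot}, the sum is at most $K\cdot2^{-4s}\cdot2^s\cdot2\omega=O(2^{-2s})\omega$. So filtering changes the advantage by $O(2^{-s})\omega$.

Now fix $r,v,w'$ and the tampered output $\zeta$. Consider Bob's labels with $B$ consistent with $v$, $B'$ consistent with $r$, and $H'(r)=w'$. For each $w$, the filtered matrices of those with $H(v)=w$ sum to at most $2^{-d_0}\beta^*$. Here $\beta^*=2\sum_yR(y,r,w')$, summed over the $y$ consistent with $v$.

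Let $\mu^*$ be $\mu$ restricted to the labels with $A$ consistent with $v$, $A'$ consistent with $r$, and $\Ext_0(X',w')=\zeta$. Let $\bar\mu$ be the sum of these matrices. Put $\eta=2^{-s-2l-m}$ and $\alpha^*=\bar\mu+\eta\alpha$. If $C_2s\ge s+2l+1$, then $X$ has entropy $k_0+1$ relative to $\alpha^*$. Lemma~\ref{lem:ops}(c), with references $\alpha^*$ and $\beta^*$, gives
\[\mu^*[\Ext_0(X,w)=c]-2^{-m}\bar\mu\le2^{-m}\eta\alpha+\Delta^*(w,c) .\]
In the advantage, the left side is paired with a matrix between $0$ and $2^{-d_0}\beta^*$. Summing over $w$ and $c$, the contribution of $(r,v,w',\zeta)$ is at most $\eta\ip\alpha{\beta^*}+\eps_0\ip{\alpha^*}{\beta^*}$.

Finally, sum over $(r,v,w',\zeta)$. By \eqref{eq:mass}, $\sum\ip{\bar\mu}{\beta^*}\le4\omega$. Also $\sum\beta^*\le2^{m+2l+2}\beta$, so $\eta\sum\ip\alpha{\beta^*}\le4\cdot2^{-s}\omega$. The lemma follows.
\end{proof}

\section{The Constructions of Non-Malleable Extractors}\label{sec:nm}

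One construction gives both extractors. Let $s$ be a multiple of $16$ with $s\ge C_3(\log\log n+\log(1/\eps))$, for a large constant $C_3$, and let $\delta=2^{-s/16}$. Below, $\Ext_1$ and $\Ext_2$ come from Theorem~\ref{thm:ext}(a) with error $\delta$. The lengths of $A,B,H$ are as in Construction~\ref{con:cb}, and $q_1$ is a large even constant.

\begin{construction}\label{con:nm}
The inputs are a source $X\in\zo^n$ and a seed $Y=(Y_1,Y_2)$.
\begin{enumerate}
\item Compute $(X_1,X_2)=\Ext_1(X,Y_1)$, where $|X_2|=q_1N$.
\item Compute $(Y_3,B,H)=\Ext_2(Y_2,X_1)$, where $|Y_3|=s/4$.
\item Read $X_2$ as a polynomial of degree less than $q_1$ over $\F_{2^N}$, and let $A=X_2(Y_3)$.
\item Let $\kappa$ be the first $s/8$ bits of $X_1$. Read $Y$ as a polynomial over $\F_{2^{s/8}}$, and let $\gamma=\kappa\circ Y(\kappa)$.
\item Output $\acb(X^*,A;B,H;\gamma)$, where $X^*=X_2$ for Theorem~\ref{thm:main} and $X^*=X$ for Theorem~\ref{thm:long}.
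\end{enumerate}
\end{construction}

The lengths are chosen in the following order. Take $|X_1|=O(s)$ to be at least $s$, and long enough to seed $\Ext_2$ on any input of at most $2^s$ bits. Take $q_1\ge64|X_1|/s$. Take $|Y_1|=O(s+\log n)$ long enough to seed $\Ext_1$. Take $|Y_2|=2|Y_1|+O(s)$, so that $|Y_2|-2|Y_1|-1$ meets the entropy requirement of $\Ext_2$. None of these constants depends on $C_3$. So for large $C_3$ we have $|Y|=O(s+\log n)\le2^{s/16}$ and $4q_1^2\le2^{s/8}$.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:long}]
In both cases $k$ will exceed the entropy requirement $O(s)$ of $\Ext_1$ by at least $1$.

If $\gamma=\gamma'$, then $\kappa$ is a root of the nonzero polynomial $Y-Y'$. Since $\Ext_1$ is strong, and $Y'$ is produced from $(Y,E)$, the string $\kappa$ is $\delta$-close to uniform given $(Y,Y')$. Hence $\Pr[\gamma=\gamma']\le\delta+|Y|2^{-s/8}\le2\delta$. It remains to bound the distinguishing advantage on the event $\gamma\ne\gamma'$.

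Let $\rho_x\le2^{-k}\sigma$ describe the source. Let $\{M^y_{y'}\}_{y'}$ be the measurement on $E$ that produces $Y'$ when $Y=y$. Define a configuration by
\[\mu(x)=\rho_x,\qquad\alpha=\sum_x\rho_x+\sigma+\frac I{\dim E},\qquad\nu(y,y')=2^{-|Y|}M^y_{y'},\qquad\beta=I .\]
It has weight $3$, the variable $X$ has entropy $k$, and $Y$ is uniform. Take any two-outcome measurement on the two outputs and $(Y,Y',E')$. Pulling it back through the tampering channel gives a distinguisher. Its advantage on the event $\gamma\ne\gamma'$ is a difference of two test values. We now apply Lemma~\ref{lem:round} three times.
\begin{enumerate}
\item Use the seeds $(Y_1,Y_1')$. The hypothesis holds by Lemma~\ref{lem:ops}(c). Afterwards $(X_1,X_2)$ is uniform, and $Y_2$ has entropy $|Y_2|-2|Y_1|$.
\item Use the seeds $(X_1,X_1')$, with the parties exchanged. The hypothesis again holds by Lemma~\ref{lem:ops}(c). Afterwards $(Y_3,B,H)$ is uniform, and $X_2$ has deficiency $2|X_1|$.
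\item Use the seeds $(Y_3,Y_3')$. The hypothesis holds by Lemma~\ref{lem:hash}, because $2^{-s/4}\cdot4q_1^22^{4|X_1|/q_1}\le\delta$. Afterwards $A$ is uniform, and $(B,H)$ has deficiency $s/2$.
\end{enumerate}
All these seeds and their tampered versions are now fixed. So $X^*,A$ and their tampered versions are variables of Alice, and $B,H$ and their tampered versions are variables of Bob. Finally, reveal $(Y(\kappa),Y'(\kappa'))$. This fixes $\gamma$ and $\gamma'$, and raises the deficiency of $(B,H)$ to $3s/4$.

The total weight is $O(1)$, and the advantage has changed by $O(\sqrt\delta)$. The variable $X$ still has entropy $k-O(s)$, and $X_2$ still has entropy $(q_1-1)N-2|X_1|$. Provided $X^*$ has entropy $k_0+m+C_2s$, Lemma~\ref{lem:cb} applies to each configuration with $\gamma\ne\gamma'$. The total error is then $O(\eps_0+\sqrt\delta)=O(\eps_0+\eps)$.

For Theorem~\ref{thm:long}, let $\Ext_0$ be the given extractor, and take $s=\Theta(d_0+\log\log n+\log(1/\eps))$. Then $k=k_0+m+O(s)$ suffices.

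For Theorem~\ref{thm:main}, let $\Ext_0$ come from Theorem~\ref{thm:ext}(a), with $q_1N=O(s)$ input bits and error $\eps$. Take $s=\Theta(m+\log\log n+\log(1/\eps))$ with a constant large enough that $m,k_0,d_0\le s$. Then $X_2$ needs entropy at most $(C_2+2)s$, which holds if $q_1$ was chosen large enough. So $k=O(s)$ suffices. Dividing $\eps$ by a constant completes the proof.
\end{proof}

\section{Privacy Amplification and Non-Malleable Codes}\label{sec:app}

\subsection{Privacy amplification}

Alice and Bob share $X$ and have private randomness. Eve holds $E$, where $H_{\min}(X|E)\ge k$, and controls their classical channel. Each party outputs a key or rejects. As in \cite{DW09,ACLV19}, a protocol has error $\eps$ if the following hold.
\begin{itemize}
\item If Eve is passive, both parties output the same key.
\item For every Eve, the probability that they accept different keys is at most $\eps$.
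\item For each party, replacing its key (when it accepts) by a fresh uniform string changes the joint state of its output and Eve's final register by at most $\eps$.
\end{itemize}
We use the protocol of \cite{DW09}. Its quantum analysis is from \cite{CV16,ACLV19}, and we recall it to track the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:pa}]
Let $\Ext$ be the given extractor, and let $t=s+\lceil\log d_0\rceil$. For a key $Z=(\kappa_1,\kappa_2)\in\F_{2^t}^2$, the tag of a $d_0$-bit message $(W_1,W_2,\dots)$ over $\F_{2^t}$ is $\kappa_2+\sum_{i\ge1}W_i\kappa_1^i$. If $Z$ is uniform, a forgery after seeing at most one tag succeeds with probability at most $2^{-s}$. Take $\nmExt$ from Theorem~\ref{thm:main} with $m=2t$ and error $2^{-s}$.

Alice sends a uniform $Y$ and computes $Z=\nmExt(X,Y)$. Bob receives $Y'$ and computes $Z'=\nmExt(X,Y')$. He sends a uniform seed $W$ with its tag under $Z'$, and outputs $\Ext(X,W)$. Alice checks the tag she receives under $Z$. If it is valid, she applies $\Ext$ to $X$ and the seed she received.

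Let $Y''=Y'$ if $Y'\ne Y$, and otherwise let $Y''$ be $Y$ with one bit flipped. Just after Eve sends $Y'$, the key $Z$ is $2^{-s}$-close to uniform given her state, $Y$, $Y'$ and $\nmExt(X,Y'')$. If $Y'\ne Y$, Bob's message can be generated from this information. If $Y'=Y$, his message reveals one tag. So Alice accepts a seed other than $W$ with probability $O(2^{-s})$.

At the same moment, $X$ has min-entropy at least $k-4t\ge k_0$ given Eve's state and $Y,Y',Z,Z'$. The seed $W$ is independent of all these. So $\Ext(X,W)$ is $2^{-s}$-close to uniform given these registers and $W$. Eve's final state and Alice's decision are generated from them. Hence both keys are secret up to error $O(2^{-s})$. If Eve answers Alice before contacting Bob, then Alice rejects except with probability $O(2^{-s})$, and the argument for Bob is unchanged.

This proves the general statement. For the first statement, increase $s$ by a constant and use Theorem~\ref{thm:ext}(b), for which $\log d_0=O(\log s+\log\log n)$.
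\end{proof}

\subsection{Non-malleable codes}

A codeword is a pair of strings $(L,R)$. Two parties share an entangled state that is independent of the codeword. One receives $L$ and the other receives $R$. Without communicating, they output strings $L'$ and $R'$. The code has error $\eps$ if for every such attack there is a distribution $\mathcal D$ on $\zo^m\cup\{\mathsf{same}\}$ with the following property. For every message $c$, the decoding of $(L',R')$ is $\eps$-close to $\mathcal D$ with $\mathsf{same}$ replaced by $c$. As in \cite{CG14}, we decode with a two-source non-malleable extractor and encode by sampling a preimage.

\begin{proof}[Proof of Theorem~\ref{thm:code}]
Let $s$ be a large constant multiple of $m$. Use Construction~\ref{con:cb} with $\Ext_0((x_1,x_2),w)=\Ext(x_1,w)\oplus x_2$. Here $\Ext$ comes from Theorem~\ref{thm:ext}(a) with error $2^{-2m}$, $|x_1|=(C_2+3)s$, and $|x_2|=m$. Treating $x_2$ as side information shows that $\Ext_0$ is a quantum-proof strong extractor with the same error, and with $k_0,d_0\le s$.

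Let $L=(p_L,\kappa_L,X,A)$ and $R=(p_R,\kappa_R,B,H)$, where $p_L,\kappa_L,p_R,\kappa_R\in\F_{2^{3m}}$. Read $L$ and $R$ as polynomials of degree $O(1)$ over this field, with constant terms $p_L$ and $p_R$. The decoder outputs
\[Z=\acb(X,A;B,H;\gamma),\qquad\gamma=\kappa_L\circ\kappa_R\circ L(\kappa_R)\circ R(\kappa_L) .\]
When the other coordinates are fixed, $(p_L,p_R)\mapsto(L(\kappa_R),R(\kappa_L))$ is a bijection. So to sample a uniform preimage of $c$, choose $\gamma,A,B,H,x_1$ uniformly, solve for $x_2$, and then solve for $p_L$ and $p_R$. This also shows that $Z$ is exactly uniform when $(L,R)$ is.

Run the attack on a uniform $(L,R)$. Let $O=\mathsf{same}$ if $(L',R')=(L,R)$, and let $O=Z'$ otherwise. We show that
\begin{equation}\label{eq:code}
(Z,O)\approx_{O(2^{-2m})}(U_m,O) .
\end{equation}
The key $\kappa_R$ is independent of $(L,L')$, and $\kappa_L$ is independent of $(R,R')$. So the probability that $O\ne\mathsf{same}$ and $\gamma=\gamma'$ is $O(2^{-3m})$.

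Let $\mu(L,L')$ be $2^{-|L|}$ times the second party's unnormalized state when the first party turns $L$ into $L'$. Let $\nu(R,R')$ be $2^{-|R|}$ times the second party's measurement operator. Take $\beta=I$, and let $\alpha$ be the second party's reduced state plus the maximally mixed state. This configuration has weight $2$, and $L$ and $R$ are uniform in it.

Reveal the two keys and their tampered versions, and then the two evaluations and their tampered versions. Each party loses $12m\le s$ bits of entropy, and the total weight is $O(1)$. Lemma~\ref{lem:cb} bounds the advantage on the event $\gamma\ne\gamma'$ by $O(2^{-2m})$. For the event $O=\mathsf{same}$, keep only the labels with $L'=L$ and those with $R'=R$. Apply the lemma with an arbitrary second advice string different from $\gamma$, and a distinguisher that ignores the second output. This proves \eqref{eq:code}.

Let $\mathcal D$ be the distribution of $O$. Encoding $c$ amounts to conditioning on $Z=c$, an event of probability $2^{-m}$. By \eqref{eq:code}, the error is $O(2^{-m})$.
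\end{proof}

\section{Discussion and Open Problems}\label{sec:open}

Our constants are very large, mainly because the widths grow so quickly with the alphabet of the deletion code. A sharper analysis of the atoms might allow a binary code and only two widths. In particular, we do not know how to combine exponentially small error with a rate close to that of \cite{Bod26}.

For long outputs, the seed length in Theorem~\ref{thm:long} and the communication in Theorem~\ref{thm:pa} are only as good as the ordinary quantum-proof extractor that is plugged in. See \cite{CW26} for recent progress on those extractors. It would also be interesting to find the best dependence on the number of tampered seeds, and to handle two sources of small entropy rate against entangled tampering.

\end{document}
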